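\documentclass[12pt]{article}
\usepackage[margin=2.3cm]{geometry}
\usepackage{amsmath,amssymb}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\IP}{{\mathbb P}}
\newcommand{\Pq}{{\mathtt P}}
\newcommand{\Eq}{{\mathtt E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\av}[1]{\big\langle #1\big\rangle}
\newcommand{\1}[1]{{\mathbf 1}\{#1\}}
\newcommand{\qed}{\hfill$\Box$\par\medskip}
\newcommand{\pf}{\noindent\textit{Proof.} }

\newtheorem{theo}{Theorem}[section]
\newtheorem{lm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\numberwithin{equation}{section}
\allowdisplaybreaks

\title{Random walks with exclusion among random conductances:
uniform quenched CLT for a tagged particle\\ out of equilibrium}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
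We consider particles that interact by exclusion and make unbounded
jumps among ergodic random conductances on the $d$-dimensional torus.
We prove a quenched invariance principle for a tagged particle when the
system is out of equilibrium. The initial configuration may be
deterministic, and the convergence is uniform in the choice of the
particle. The limit is a diffusion driven by the hydrodynamic density.
For translation invariant conductances we obtain the nonequilibrium
central limit theorem for a tagged particle in the symmetric simple
exclusion process, in any dimension $d\geq2$, and in dimension one when
the particles can overtake each other. This limit was previously known
only after averaging over the particles.
\\[.3cm]\textbf{Keywords:} tagged particle, exclusion process,
self-diffusion, ergodic environment, unbounded jumps
\\[.3cm]\textbf{AMS 2020 subject classifications:} 60K35, 60K37, 60F17
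\end{abstract}

\section{Introduction and results}
\label{s_intro}

Place particles on a positive fraction of the sites of a large
electrical network. Each particle tries to jump along each bond at a
rate equal to its conductance, and jumps to occupied sites are
suppressed. The density of the particles then evolves by a heat
equation. Now paint one particle red. In this paper we find the
large-scale motion of the red particle when the density is not constant.

Our starting point is the work of Gallesco and Popov~\cite{GP} on a
single walker with unbounded jumps among ergodic conductances on~$\Z$.
They passed from a central limit theorem that is accurate for
\emph{most} starting points of a diffusive window to one that is
accurate for \emph{all} of them. Their motivation came from the Knudsen
gas in a random tube, for which one compares the transport of the gas
with the diffusion of an individual molecule~\cite{CPSV}. The molecules
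of a Knudsen gas do not interact. As soon as they do, the passage from
most particles to a given particle is a long-standing problem, even when
the conductances are constant.

Let us recall what is known. For the symmetric exclusion process in
equilibrium, Kipnis and Varadhan~\cite{KV} proved that the tagged
particle converges to a Brownian motion; see also~\cite{DFGW,Spohn}.
Their method needs the environment seen from the particle to be
stationary. Out of equilibrium, Quastel~\cite{Q} obtained the
hydrodynamic limit for coloured particles. Building on this,
Rezakhanlou~\cite{Rez} showed that the empirical measure of the
trajectories of all the particles converges to the law of a diffusion;
see also~\cite{QRV}. This is the closest earlier result. It describes a
particle chosen uniformly at random, but says nothing about any
specified particle, such as the one that starts at the origin. For a
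specified particle, nonequilibrium limit theorems have been proved for
the nearest-neighbor exclusion process on~$\Z$, with or without random
conductances~\cite{JL1,JL2}, for one-dimensional zero-range
processes~\cite{JLS} and locally interacting Brownian
motions~\cite{Gri}, and for exclusion with heavy-tailed jumps~\cite{Jara}.
As far as we know, the problem has remained open for the diffusive
exclusion processes of~\cite{KV}, in particular for the
nearest-neighbor process in dimension $d\geq2$.

We solve it here, and we allow random conductances and unbounded jumps
as in~\cite{GP}. The idea is to study the conditional law of the red
particle given the \emph{uncoloured configuration at the same time}.
Two nearby particles can trade places while the configuration is
restored. Because of this, the conditional law dissipates like the law
of a random walk among degenerate conductances on the set of particles.
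This holds whatever the law of the configuration is, so we never need to
know the environment seen from the red particle. An argument of Nash
type then shows that the red particle becomes a typical one before it
has moved a macroscopic distance.

We turn to the formal definitions. We write $|\cdot|$ for the supremum
norm and for the distance it induces on a torus, $B(x,r)$ for closed
balls, and $e_1,\dots,e_d$ for the coordinate vectors. The
\emph{environment} is a family of conductances
$\omega_{x,y}=\omega_{y,x}\geq0$ indexed by the bonds $\{x,y\}$, that
is, by all pairs of distinct sites of~$\Z^d$. Its law~$\IP$ is
stationary and ergodic under the shifts $(\theta_z)_{z\in\Z^d}$, and
$\av{\cdot}$ is the expectation under~$\IP$. We make two assumptions.

\medskip\noindent
\textbf{Condition E.} There is $\kappa\in(0,1]$ such that $\IP$-a.s.\
$\omega_{0,z}\geq\kappa$ for $z=e_1,\dots,e_d$. If $d=1$, the same bound
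holds also for $z=m$, for some integer $m\geq2$.

\medskip\noindent
\textbf{Condition K.} There is a deterministic even function $p\geq0$
with $\sum_z|z|^2p(z)<\infty$ such that $\IP$-a.s.\
$\omega_{0,z}\leq p(z)$ for all~$z$.

\medskip
We call the translates of the bonds in Condition~E \emph{basic}.
Condition~K is weaker than its namesake in~\cite{GP}. The choice
$\omega_{x,y}=p(y-x)$ gives the usual symmetric simple exclusion
process, with jumps of finite variance.

Let $\T=(\R/\Z)^d$ and $\T_N=(\Z/N\Z)^d$. Let $\omega^N$ be the
$N\Z^d$-periodic environment that agrees with~$\omega$ on the bonds
whose lexicographically smaller end is in $[0,N)^d$. We project it
to~$\T_N$, keeping parallel bonds distinct. A \emph{state} is a pair
$(y,\eta)$ with $\eta\in\{0,1\}^{\T_N}$ and $\eta_y=1$; here $y$ is the
position of the tagged particle. Empty sites are called holes. Each
bond~$b$ rings at rate~$\omega^N_b$. If exactly one of its ends is
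occupied, the particle there jumps to the other end, and otherwise
nothing happens. Denote the resulting state by $T_b(y,\eta)$, its
configuration by~$\eta^b$, and put $\nabla_bg=g\circ T_b-g$. This
defines a Markov process $(X_t,\eta_t)$. Its quenched law and
expectation are $\Pq_\omega^{x,\eta}$ and $\Eq_\omega^{x,\eta}$, or
simply $\Pq$ and~$\Eq$. The rescaled trajectory is
\[
 Z^N_t=N^{-1}X_{tN^2}\in\T,\qquad t\geq0.
\]

The limit involves two symmetric matrices, which are defined on~$\Z^d$.
Call a function of~$\omega$, or of $(\omega,\eta)$, \emph{local} if it
is continuous and depends on finitely many coordinates. Let
$\nu_\varrho$ be the Bernoulli product measure of density
$\varrho\in(0,1)$, and $\av{\cdot}_\varrho$ the expectation under
$\IP\otimes\nu_\varrho$. For $a\in\R^d$ and local~$\chi$ let
$G_{a,\chi}(y,\eta)=a\cdot y+\chi(\theta_y\omega,\theta_y\eta)$. Define
\begin{align}
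 a\cdot Aa&=\frac12\inf_{\chi=\chi(\omega)}\sum_z
 \av{\omega_{0,z}(a\cdot z+\chi\circ\theta_z-\chi)^2},\label{defA}\\
 a\cdot D(\varrho)a&=\frac1{2\varrho}\inf_{\chi=\chi(\omega,\eta)}\sum_b
 \av{\omega_b\,\eta_0\big(\nabla_bG_{a,\chi}(0,\eta)\big)^2}_\varrho,
 \label{defD}
\end{align}
where both infima are over local functions. Thus $A\geq\kappa\,\mathrm{Id}$
is the diffusion matrix of a lone walker, and $D$ is the self-diffusion
matrix, in the variational form of~\cite{Spohn}. Being an infimum of
continuous functions, \eqref{defD} is measurable in~$\varrho$. We check
in Section~\ref{s_forms} that $D$ is uniformly positive definite on
compact subsets of $(0,1)$.

For $\sigma>0$, we say that $\eta$ is \emph{$\sigma$-mixed} on
$U\subset\T_N$ if for each $x\in U$ the proportion of occupied sites in
$B(x,N^{1/3})$ belongs to $[\sigma,1-\sigma]$. Our initial states
$(x_N,\eta^N)$ are deterministic and satisfy

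\medskip\noindent
\textbf{Condition I.} We have $x_N/N\to u_0\in\T$, and
$N^{-d}\sum_x\eta^N_x\delta_{x/N}$ converges weakly to $\rho_0(u)\,du$
for a measurable $\rho_0:\T\to[0,1]$. For some $\sigma,r_0>0$ and all
large~$N$, the configuration $\eta^N$ is $\sigma$-mixed on
$B(x_N,2r_0N)$.

\medskip
Let $\rho$ solve $\partial_t\rho=\dv(A\nabla\rho)$ with
$\rho(0,\cdot)=\rho_0$. For $t>0$ it is smooth and takes values
in~$(0,1)$. Consider the linear equation
\begin{equation}
\label{FP}
 \partial_tf=\dv\Big(D(\rho)\nabla f+f\,\big(A-D(\rho)\big)\nabla\log\rho\Big).
\end{equation}
On each interval $[s,t]\subset(0,\infty)$ it is uniformly parabolic with
bounded coefficients. By the classical theory~\cite{Aro}, it has a unique
weak solution in $L^2([s,t];H^1(\T))$ for each $f(s,\cdot)\in L^2$, and
this solution is given by a continuous transition density $q(s,u;t,v)$.
We put $Q_{s,t}\phi(u)=\int q(s,u;t,v)\phi(v)\,dv$.

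\begin{theo}
\label{main}
Assume Conditions~E and~K. For $\IP$-almost every~$\omega$, the following
holds for every sequence $(x_N,\eta^N)$ that satisfies Condition~I.
Under $\Pq_\omega^{x_N,\eta^N}$, the process $Z^N$ converges in law, in
the Skorokhod space, to a continuous process~$Y$. The law of~$Y$ is
characterized by two properties:
\begin{itemize}
\item[(i)] on $(0,\infty)$, $Y$ is a Markov process with transition
density~$q$;
\item[(ii)] $Y_0=u_0$, and $t^{-1/2}|Y_t-u_0|$ is tight as $t\to0$.
\end{itemize}
\end{theo}

So $Y$ is the diffusion started at~$u_0$ with generator
$\dv(D(\rho)\nabla\,\cdot)-((A-D(\rho))\nabla\log\rho)\cdot\nabla$. The
particle diffuses with the self-diffusion matrix of the local density,
and is carried along by the current of the other particles. We write
$E^{u_0}$ for the expectation of~$Y$. The next theorem contains the
problem in its classical form, and the analogue of the uniform CLT
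of~\cite{GP}.

\begin{theo}
\label{uniform}
Assume Conditions~E and~K. For $\IP$-almost every~$\omega$ the following
statements hold.
\begin{itemize}
\item[(i)] Let $\rho_0:\T\to[0,1]$ be continuous, with $0<\rho_0(0)<1$.
Put the tagged particle at~$0$, and occupy the other sites~$x$
independently with probabilities $\rho_0(x/N)$. Then $Z^N$ converges in
law to~$Y$ started at~$0$. This is true both on average over the initial
configurations and for almost every realization of them.
\item[(ii)] Let $\eta^N$ have the profile~$\rho_0$ and be
$\sigma$-mixed on all of~$\T_N$. Then for every bounded continuous
functional~$F$ on the Skorokhod space,
\[
 \lim_{N\to\infty}\ \max_{x:\,\eta^N_x=1}
 \Big|\Eq_\omega^{x,\eta^N}[F(Z^N)]-E^{x/N}[F(Y)]\Big|=0 .
\]
\end{itemize}
\end{theo}

We comment on the assumptions. No regularity of~$\rho_0$ is required in
Theorem~\ref{main}, and the particle may start on a discontinuity of the
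profile. Some condition allowing the particles to overtake is necessary
for $d=1$, since the nearest-neighbor tagged particle is
subdiffusive~\cite{Arr}. The mixing requirement in Condition~I is used
only near time zero. It excludes a start in a vacuum or in a completely
jammed region, and we do not know whether it can be removed.

The proof does not use the results of~\cite{Q,Rez}, but it borrows
several ideas. The link between dissipation, spreading and displacement
is due to Nash~\cite{Nash}; for degenerate conductances see~\cite{MO}.
Comparing two starting points through the overlap of their laws and the
increment of a monotone functional is in the spirit of~\cite{BDKY}.
Corrected test functions were used for particle systems in~\cite{GJ}.
Closed forms are the basis of the non-gradient method~\cite{Var,Q}, and
we combine them with two-scale convergence as in~\cite{ZP}. The
hydrodynamic limit of the uncoloured system is known in great
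generality~\cite{Fag}.

Section~\ref{s_aux} contains the auxiliary results. The main ones are a
gradient estimate, a confinement and spreading estimate, and a Liouville
theorem. Section~\ref{s_proof} contains the proofs of the theorems. The
letters $C,c$ denote positive constants that may change from line to
line. They never depend on~$N$, which is always assumed large. Functions
of states are extended by zero to the pairs $(y,\eta)$ with $\eta_y=0$.
Inside~$\Eq$ we often omit the argument~$\eta_t$.

\section{Auxiliary results}
\label{s_aux}

In Sections~\ref{s_one}--\ref{s_conf} we use only the deterministic
bounds of Conditions~E and~K, which $\omega^N$ also satisfies. The
initial configuration~$\eta_0$ is deterministic, and contains at least
one particle and one hole.

\subsection{A lone walker and the density of particles}
\label{s_one}

Let $S$ be the walk of a lone particle on~$\T_N$, with generator~$L$ and
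kernel $P_t(x,y)$. Put
$\Gamma F(x)=(LF^2-2FLF)(x)=\sum_z\omega^N_{x,x+z}(F(x+z)-F(x))^2$.

\begin{lm}
\label{lone}
For all $x,z$ we have
\begin{itemize}
\item[(i)] $\sum_yP_t(x,y)|y-x|^2\leq Ct$ for $t>0$;
\item[(ii)] $\sum_y|P_t(x,y+z)-P_t(x,y)|\leq C(|z|/\sqrt t)^{4/(d+4)}$ for
$0<t\leq N^2$.
\end{itemize}
\end{lm}

\pf Condition~E and Nash's inequality give $P_t(x,y)\leq Ct^{-d/2}$ for
$t\leq N^2$, see~\cite{CKS}. Part~(i) is clear for $t\leq1$ and for
$t\geq N^2$. In between we follow~\cite{Nash,Bass}. Let
$M(t)=t+\sum_yP_t(x,y)|y-x|^2$, let $H(t)$ be the entropy of
$P_t(x,\cdot)$, and let $Q=H-\frac d2\log t+C$, with $C$ so large that
$Q\geq0$. Sum by parts in the expression for~$M'$. The bonds longer
than~$\sqrt t$ contribute at most
$C\sum_{|z|>\sqrt t}p(z)(|z|^2+|z|\sqrt M)\leq C\sqrt{M/t}$. The other
bonds contribute at most $C\sqrt{H'M}$ by the Cauchy--Schwarz
inequality, because $H'$ dominates the Dirichlet form of
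$\sqrt{P_t(x,\cdot)}$. Hence $(\sqrt M)'\leq C(t^{-1/2}+\sqrt t\,H')$,
and an integration by parts gives $\sqrt{M/t}\leq C(1+Q)$. The maximal
entropy bound $H\leq\frac d2\log M+C$ reads
$Q\leq d\log\sqrt{M/t}+C$. Therefore $Q$ and $M/t$ are bounded.

For~(ii), let $|z|\leq\sqrt t$ and $K\geq2$. The Dirichlet form of
$P_t(x,\cdot)$ is at most $t^{-1}P_t(x,x)\leq Ct^{-1-d/2}$. So the sum
over $B(x,K\sqrt t)$ is at most $CK^{d/2}|z|/\sqrt t$. The rest of the
sum is at most $CK^{-2}$ by~(i). It remains to optimize over~$K$.
\qed

By duality, the mean density $\rho^N_t(x)=\Eq[\eta_t(x)]$ equals
$P_t\eta_0(x)$. Let $\mathcal A_\ell F(x)$ be the average of~$F$ over
$B(x,\ell)$. By Lemma~\ref{lone}, if $0\leq F\leq1$ and $t\leq N^2$, then
\begin{equation}
\label{smooth}
 |P_tF-P_t\mathcal A_\ell F|\leq C(\ell/\sqrt t)^{4/(d+4)} .
\end{equation}
We also use Liggett's correlation inequality
\cite[Proposition~VIII.1.7]{Lig}: for $U\subset\T_N$,
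\begin{equation}
\label{neg}
 \Eq\prod_{x\in U}\eta_t(x)\leq\prod_{x\in U}\rho^N_t(x),\qquad
 \Eq\prod_{x\in U}(1-\eta_t(x))\leq\prod_{x\in U}(1-\rho^N_t(x)).
\end{equation}

Let $\ell_x=\ell_x(\eta)$ be the smallest integer $\ell\geq1$ such that
$B(x,\ell)$ contains a particle and a hole. Let $\pi_x=\pi_x(\eta)$ be
the particle nearest to~$x$, with ties broken by a fixed order on the
vectors $\pi_x-x$. We extend a function~$g$ of states to all sites by
\[
 \bar g(x,\eta)=g(\pi_x,\eta).
\]
The particles $\pi_x$ and $\pi_{x+e_i}$ lie in $B(x,\ell_x+2)$. For
$d=1$ they are equal or consecutive. Since
$\sum_x(1+|x|)^{-d-1}<\infty$, for $g\geq0$ we have
\begin{equation}
\label{count}
 \sum_x\ell_x^{-d-1}\big(\bar g(x)+\bar g(x+e_i)\big)\leq C\sum_yg(y).
\end{equation}
Finally, $\ell_x\leq N$, so that \eqref{neg} implies, for fixed
$\sigma',r>0$,
\begin{equation}
\label{tail}
 \sigma'\leq\rho_t^N\leq1-\sigma'\text{ on }B(x,rN)
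 \quad\Longrightarrow\quad
 \Pq[\ell_x(\eta_t)>\ell]\leq2e^{-c\ell^d}\text{ for all }\ell\geq1 .
\end{equation}

\subsection{Exchanging two particles}
\label{s_exch}

A \emph{word} is a finite sequence of bonds. It acts on states through
the maps~$T_b$. The \emph{overlap} of two states at time~$t$ is the
total mass of the minimum of the laws at time~$t$ of the processes
started from them. It is nondecreasing in~$t$.

\begin{lm}
\label{exch}
There is a function $\Lambda(\ell)=e^{o(\ell^d)}$, not depending on~$N$,
with the following properties. Let $B(x,\ell)$ contain a hole and two
particles $y,y'$ of~$\eta$, which are consecutive if $d=1$.
\begin{itemize}
\item[(i)] Some word of at most $C\ell$ basic bonds in $B(x,C\ell)$ takes
$(y,\eta)$ to $(y',\eta)$. It can be chosen from a list of at most
$\Lambda(\ell)$ words that depends only on $x$ and~$\ell$.
\item[(ii)] The overlap of $(y,\eta)$ and $(y',\eta)$ at time~$\ell^2$ is
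at least $1/\Lambda(\ell)$.
\end{itemize}
Part~(i) holds also on~$\Z^d$.
\end{lm}

\pf (i) On a cycle that contains a hole, the particles can be rotated so
that any one of them takes the place of any other, with the occupied set
unchanged. So it is enough to bring the two particles and a hole onto a
cycle of basic bonds of bounded length. We then rotate, and apply the
first part of the word in reverse order.

Let $d\geq2$. A hole can be moved along any nearest-neighbor path, and
a path can avoid two given sites at the price of a bounded detour. Move
the first particle step by step towards the second, each time bringing
a hole in front of it without disturbing either of them. The first step
takes $O(\ell)$ moves. Each later step takes $O(1)$ moves, as the site
just vacated is a hole. When the particles are adjacent, bring a hole to
a unit square that contains both. The number of possible words is at most
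$(C\ell^d)^{C\ell}=e^{o(\ell^d)}$.

Let $d=1$. If the particles are not adjacent, move one of them across
the gap until they are. If they are adjacent, move the nearest hole next
to them. In both cases the particles and a hole now occupy three
consecutive sites, and these lie on a cycle $v,v+1,\dots,v+m,v$. The
number of possible words is polynomial in~$\ell$.

(ii) Let the word in~(i) have length~$k$, and let $U$ be the set of ends
of its bonds. In the process started from $(y,\eta)$, require that the
bonds touching~$U$ ring during $[0,1]$ exactly as prescribed by the word.
In the process started from $(y',\eta)$, require that they do not ring.
If the other clocks are the same, the two processes agree at time~$1$.
Thus
\begin{equation}
\label{brute}
 \text{the overlap at time $1$ is at least }
 e^{-Ck}\kappa^k/k!\geq e^{-C\ell\log(2\ell)} .
\end{equation}
This proves~(ii) for $d\geq2$.

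For $d=1$ we first bring the two particles and a hole to within a
bounded distance, using the same clocks in both processes, and then
apply~\eqref{brute}. We need two facts about the lone walker, lifted
to~$\Z$.

Let $n$ be large, and let $h(v)$ be the probability that the walk started
at~$v$ leaves $(0,n)$ to the right. Comparison with a linear function
shows that the Dirichlet form of~$h$ is at most $C/n$. Hence
$(1-h(n-j))^2\leq Cj/n$, and $h(n-j)\geq1/2$ for $j=\lceil cn\rceil$.
By the bound $P_t(x,y)\leq Ct^{-1/2}$, the exit time is at most $Cn^2$
with probability at least~$7/8$. A jump longer than~$n$ occurs by that
time with probability at most $Cn^2\sum_{|z|>n}p(z)\leq1/8$. Iterating,
we find $\eps=\eps(n)>0$ such that, with probability at least
$4^{-1-Ck/n}$,
\begin{equation}
\label{ballistic}
 \text{$S$ has no jump longer than~$n$, and $S_t-S_0\geq2\eps t-2n$,
 until $S_t-S_0\geq k$.}
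\end{equation}

Next, Lemma~\ref{lone} and the strong Markov property show that
$\sup_{s\leq t}|S_s-S_0|\geq r$ (in the distance of the torus) has
probability at most $Ct/r^2$. Applying this twice, we see that
$\sup_{s\leq t}|S_s-S_0|\geq3r$ has probability at most
$(Ct/r^2)^2+t\sum_{|z|>r}p(z)$. Take $t=2^{i+1}$ and
$3r=M+j+\eps(2^i-1)$, and sum over $i\geq0$ and $j\geq1$. The double
series converges by Condition~K. So, for $M=M(n)$ large enough,
\begin{equation}
\label{cone}
 2\sum_{j\geq1}\max_{S_0}
 \Pq\big[|S_t-S_0|\geq M+j+\eps t\text{ for some }t\big]\leq\frac12 .
\end{equation}

Suppose first that $y'-y=k$ is large compared with~$M$ and~$n$. Let
$J=[y,y']$, and define the depth of a site of~$J$ as its distance to the
nearer end of~$J$. The bonds leaving~$J$ have bounded total rate. So with
probability at least~$c(n)$, at time~$1$ our two particles have moved
inwards to depth $M+3n$, and no other particle is in~$J$. Restart the
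clock. Consider two lone walkers started from these positions and,
independently, the exclusion process of the remaining particles. This
system can be coupled to agree with the true one until two of its
particles meet. In the stirring construction, each remaining particle is
replaced by a path with the law of~$S$. Hence by~\eqref{cone}, with
probability at least~$1/2$ none of them is at depth $M+\eps t$ or more at
any time~$t$. Require also~\eqref{ballistic} for both walkers, in the
inward direction. Then the walkers stay deeper than $M+2\eps t$ until
they come within distance~$2n$ of each other. This happens before time
$k/\eps$, and with no meeting.

Suppose now that $y'=y+1$, and that the nearest hole is at a large
distance~$k$ from the pair, say at $y-k$. The holes also perform an
exclusion process. Repeat the argument with $J=[y-k,y'+k-1]$ and with this
hole as the only walker, stopped when it comes within distance~$2n$
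of~$y$. Until then no hole reaches $y$ or~$y'$, so these two particles do
not move.

In both cases $k\leq2\ell$, and bounded~$k$ is covered by~\eqref{brute}.
So for every large~$n$, the overlap at time $C(n)\ell$ is at least
$c(n)e^{-C\ell/n}$. Together with~\eqref{brute} for small~$\ell$, this
gives~(ii).
\qed

\subsection{The gradient estimate}
\label{s_grad}

Let $\mu_t$ be the law of~$\eta_t$, and let $\mathcal P_t$ be the
semigroup of $(X_t,\eta_t)$. If we sum the laws of $(X_t,\eta_t)$ over all
choices of the tagged particle in~$\eta_0$, we obtain the measure
\[
 \mathfrak m_t(y,\eta)=\eta_y\,\mu_t(\eta).
\]
In particular $\mathfrak m_t\mathcal P_s=\mathfrak m_{t+s}$. A family
$(g_t)_{t\geq t_1}$ of nonnegative functions of states, where $t_1>0$, is
called a \emph{subsolution} if
$g_{t+s}\mathfrak m_{t+s}\leq(g_t\mathfrak m_t)\mathcal P_s$ for all
$t\geq t_1$ and $s\geq0$. It is a \emph{solution} if equality holds.
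Constants are solutions, and so is $\Pq[X_t=y\mid\eta_t=\eta]$.

\begin{prop}
\label{grad}
There is a function $W(\ell)=e^{o(\ell^d)}$, $W\geq1$, such that the
following holds. Let $1<\alpha\leq2$, let $g$ be a subsolution, and put
$h=g^{\alpha/2}$ and $\Psi(t)=\Eq\sum_yg_t(y)^\alpha$. Then $\Psi$ is
nonincreasing, and for $t\geq t_1$,
\[
 \int_t^\infty\sum_{x,i}\Eq\,
 \frac{(\bar h_s(x+e_i)-\bar h_s(x))^2}{W(\ell_x)}\,ds
 \leq\frac{C}{\alpha-1}\Psi(t).
\]
\end{prop}

\pf Start the process at time~$t$ from the measure~$\mathfrak m_t$, and
let $a=g_t(X_t,\eta_t)$ and $b=g_{t+T}(X_{t+T},\eta_{t+T})$. Since $g$ is
a subsolution, the integral of $b^{\alpha-1}(a-b)$ is nonnegative. The
inequality between arithmetic and geometric means gives
\[
 a^\alpha-b^\alpha-\alpha b^{\alpha-1}(a-b)
 \geq(\alpha-1)(a^{\alpha/2}-b^{\alpha/2})^2 .
\]
Therefore, with
$\delta_{t,T}(y,\eta)=\Eq^{y,\eta}_\omega
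[(h_t(y,\eta)-h_{t+T}(X_T,\eta_T))^2]$, we have
\begin{equation}
\label{diss}
 (\alpha-1)\,\Eq\sum_y\delta_{t,T}(y,\eta_t)\leq\Psi(t)-\Psi(t+T).
\end{equation}
Let $y,y',\ell$ be as in Lemma~\ref{exch}. Integrate
\[
 (h_t(y,\eta)-h_t(y',\eta))^2\leq
 2(h_t(y,\eta)-h_{t+\ell^2}(\cdot))^2
 +2(h_t(y',\eta)-h_{t+\ell^2}(\cdot))^2
\]
against the minimum of the two laws at time~$\ell^2$. For $y=\pi_x$ and
$y'=\pi_{x+e_i}$ we get, on the event $\ell_x+2=\ell$,
\[
 (\bar h_t(x+e_i)-\bar h_t(x))^2\leq
 2\Lambda(\ell)\sum_{v\in B(x,\ell)}\delta_{t,\ell^2}(v,\eta).
\]
Take $W(\ell-2)=\Lambda(\ell)\ell^{d+4}$ and sum over $x$ and~$\ell$.
By~\eqref{diss}, the integrand in the statement is at most
$C(\alpha-1)^{-1}\sum_\ell\ell^{-4}(\Psi(s)-\Psi(s+\ell^2))$. To
conclude, note that
$\int_t^\infty(\Psi(s)-\Psi(s+\ell^2))\,ds\leq\ell^2\Psi(t)$.
\qed

The two states compared in this proof have the same
weight~$\mu_t(\eta)$. This is why no information about~$\mu_t$ was
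needed. Observe also that whenever \eqref{tail} applies, every moment of
$W(\ell_x)$ is bounded uniformly in~$N$.

\subsection{Confinement and spreading}
\label{s_conf}

We now show that, in a short macroscopic time, the tagged particle stays
near its starting point and its law acquires a uniformly integrable
density with respect to $N^{-d}\mathfrak m_t$. Let $t_N=N^{3/4}$ and
$\alpha=1+\frac1{4d}$.

\begin{prop}
\label{conf}
Given $\sigma,r_0>0$, there are $C,r_1>0$ with the following property.
Let $0<r\leq r_1$, $R=rN$ and $N\geq N_0(r,\sigma,r_0)$. Start from any
state $(x_0,\eta_0)$ such that $\eta_0$ is $\sigma$-mixed on
$B(x_0,2r_0N)$, and let $\tau=\inf\{t:|X_t-x_0|\geq R\}$. Then, for
$0<s\leq1$ and $t=t_N+sR^2$,
\begin{itemize}
\item[(i)] $R^{-d}\,\Eq\sum_y
\big(R^d\,\Pq[X_t=y,\tau>t\mid\eta_t]\big)^\alpha\leq Cs^{-1/7}$;
\item[(ii)] $\Pq[\tau\leq t]\leq Cs^{1/12}+Ct_N/R$.
\end{itemize}
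\end{prop}

\pf Apply \eqref{smooth} with $\ell=N^{1/3}$, and Lemma~\ref{lone}(i).
If $r_1\leq r_0/8$ is small enough, we obtain
$\sigma/3\leq\rho^N_t\leq1-\sigma/3$ on $B(x_0,r_0N)$ for
$t_N\leq t\leq t_N+R^2$. By~\eqref{tail}, at these times all moments of
$\ell_x$ and $W(\ell_x)$ are bounded for $x\in B:=B(x_0,2R)$.

In this proof we use~$s$ as the time variable. Accordingly, $L$ and
$\Gamma$ are multiplied by~$R^2$, and the lone walker is speeded up
by~$R^2$. The function
\[
 g_s(y,\eta)=R^d\,\Pq[X_t=y,\tau>t\mid\eta_t=\eta],\qquad t=t_N+sR^2,
\]
is a subsolution, it vanishes outside $B(x_0,R)$, and
$R^{-d}\sum_yg_s(y,\eta)\leq1$ for every~$\eta$. Let $\Psi(s)$ be the
left-hand side of~(i), let $h=g^{\alpha/2}$, and let
\[
 I(s)=R^{2-d}\sum_{x,i}\Eq\,
 \frac{(\bar h_s(x+e_i)-\bar h_s(x))^2}{W(\ell_x)} .
\]
Proposition~\ref{grad} says that $\int_s^\infty I\leq C\Psi(s)$. Put
$\beta=1-\alpha/2\in[\frac38,\frac12)$, and note that
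\begin{equation}
\label{power}
 |a-b|\leq2\,|a^{\alpha/2}-b^{\alpha/2}|\,(a+b)^\beta,\qquad a,b\geq0.
\end{equation}

\smallskip\noindent\textit{Step 1: spreading.}
For $a\geq0$ we have
$Wa^{2\beta}\leq\ell^{-d-1}a+(W\ell^{d+1})^{1/(1-2\beta)}$. So
\eqref{power}, the Cauchy--Schwarz inequality and~\eqref{count} give
\[
 R^{1-d}\sum_{x\in B,\,i}\Eq|\bar g(x+e_i)-\bar g(x)|\leq C\sqrt I .
\]
In the same way, $R^{-d}\sum_{x\in B}\Eq\,\bar g(x)\leq C(1+\Psi)$. Use
norms on~$B$ with respect to $R^{-d}$ times the counting measure. For
each~$\eta$, H\"older's inequality and $\|g\|_1\leq1$, followed by the
Sobolev inequality on a cube, yield
\[
 \|g\|_\alpha^\alpha\leq\|\bar g\|_{d/(d-1)}^{1/4}
 \leq C\Big(R^{1-d}\sum_{x\in B,\,i}|\bar g(x+e_i)-\bar g(x)|
 +\|\bar g\|_1\Big)^{1/4},
\]
where $d/(d-1)=\infty$ if $d=1$. Taking expectations, we obtain
$\Psi^4\leq C(\sqrt I+1+\Psi)$, and so $\Psi^8\leq C(1+I)$ on $[0,1]$.
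For large~$k$, consider the interval of times in $[0,1]$ at which
$2^k<\Psi\leq2^{k+1}$. There $I\geq c2^{8k}$, while the integral of~$I$
over this interval is at most~$C2^k$. Its length is thus at most
$C2^{-7k}$. Summing over~$k$, we get~(i).

\smallskip\noindent\textit{Step 2: the drift caused by the other particles.}
For $F:\T_N\to\R$ and any function~$g$ of states, we have for each~$\eta$
\begin{equation}
\label{newton}
 \sum_yg(y)\sum_b\omega^N_b\nabla_bF(y,\eta)
 =\sum_yg(y)LF(y)
 +\sum_{b=\{v,w\}}\omega^N_b\eta_v\eta_w(g(w)-g(v))(F(w)-F(v)),
\end{equation}
in the original time scale. Indeed, the last sum removes the suppressed
jumps, and these come in opposite pairs. Let
$f_s(y)=\Eq g_s(y)$, and write $\mathcal M_s(F)=\Eq F(X_{t\wedge\tau})$.
By~\eqref{newton},
\begin{equation}
\label{dynkin}
 \Big|\frac d{ds}\mathcal M_s(F)-R^{-d}\sum_yf_s(y)LF(y)\Big|\leq\mathcal J_s(F),
\end{equation}
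where
\[
 \mathcal J_s(F)=R^{2-d}\sum_{b=\{v,w\}}\omega^N_b\,
 \Eq\big[\eta_v\eta_w|g_s(w)-g_s(v)|\big]\,|F(w)-F(v)| .
\]
The bonds longer than~$R$ contribute at most $C\|F\|_\infty$ to
$\mathcal J_s(F)$, by Condition~K. Any other contributing bond
$b=\{v,v+z\}$ lies in~$B$. Join its ends by a shortest nearest-neighbor
path whose shape depends only on~$z$, and let $W_b$ be the average of
$W(\ell_x)$ over the steps $\{x,x+e_i\}$ of the path. The moments
of~$W_b$ are bounded. By the Cauchy--Schwarz inequality along the paths
and Condition~K, the sum over these bonds satisfies
\[
 R^{2-d}\sum_b\omega^N_b\,\Eq\big[(\bar h(w)-\bar h(v))^2/W_b\big]\leq CI .
\]
Also $\Eq[W_b(g(v)+g(w))^{2\beta}]\leq C(f(v)+f(w))^{2\beta}$, because
$2\beta<1$. Using~\eqref{power} and H\"older's inequality, we obtain
\[
 \mathcal J_s(F)\leq C\|F\|_\infty+C\sqrt I\,
 \Big(R^{-d}\sum_yf_s\,\Gamma F\Big)^\beta
 \Big(R^{-d}\sum_y\Gamma F\Big)^{1/2-\beta}.
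\]
Fix $s\leq1/2$ and let
$\mathcal Q(F)=\int_s^{2s}R^{-d}\sum_yf_{s'}\Gamma F\,ds'$. Since
$\int_s^{2s}I\leq Cs^{-1/7}$, we conclude that
\begin{equation}
\label{Jbound}
 \int_s^{2s}\mathcal J_{s'}(F)\,ds'\leq Cs+Cs^{-1/14}\mathcal Q(F)^\beta
 \qquad\text{if}\quad\|F\|_\infty+R^{-d}\sum_y\Gamma F\leq C .
\end{equation}

\smallskip\noindent\textit{Step 3: confinement.}
Let $\phi(x)=1\wedge(|x-x_0|/R)$. As the conductances are not constant,
$L\phi$ is large, and we correct~$\phi$ on the time scale~$s$. Put
\[
 F=(1-sL)^{-1}\phi,\qquad \psi=s(1-sL)^{-1}\Gamma F\geq0 .
\]
By Lemma~\ref{lone}(i), $|F-\phi|\leq C\sqrt s$, and hence
$|LF|\leq C/\sqrt s$. The resolvent decreases the Dirichlet form, so
$R^{-d}\sum\Gamma F\leq R^{-d}\sum\Gamma\phi\leq C$. Next, $\psi(x)$ is
the second moment of the martingale
$F(S_u)-F(x)-\int_0^uLF(S_{u'})\,du'$, where $S_0=x$, at an independent
exponential time of mean~$s$. Lemma~\ref{lone}(i) and the bounds on~$F$
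give $\psi\leq Cs$. Since $L\psi=\psi/s-\Gamma F$, we have
\[
 R^{-d}\sum\Gamma\psi=-2R^{-d}\sum\psi L\psi\leq2R^{-d}\sum\psi\,\Gamma F\leq Cs .
\]
So \eqref{Jbound} applies to both $F$ and $\psi/\sqrt s$. Let
$\mathcal Q=\mathcal Q(F)+\mathcal Q(\psi/\sqrt s)$.

Take $H=K\psi-\psi^2/s$ with $K=1+2\|\psi\|_\infty/s\leq C$. Then
$|H|\leq Cs$, the increments of~$H$ are at most $C$ times those
of~$\psi$, and
\[
 LH=(K-2\psi/s)(\psi/s-\Gamma F)-\Gamma\psi/s\leq C-\Gamma F-\Gamma\psi/s .
\]
Integrate \eqref{dynkin} for~$H$ over $[s,2s]$. This gives
$\mathcal Q\leq Cs+Cs^{3/7}\mathcal Q^\beta$. Hence $\mathcal Q\leq C$,
and then $\mathcal Q\leq Cs^{3/7}$. Now integrate \eqref{dynkin} for~$F$.
As $\beta\geq3/8$, we get
\[
 |\mathcal M_{2s}(\phi)-\mathcal M_s(\phi)|
 \leq C\sqrt s+Cs^{-1/14+9/56}\leq Cs^{1/12}.
\]
Sum this over dyadic values of~$s$. Part~(ii) follows, because
$\mathcal M_0(\phi)\leq Ct_N/R$ and
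$\Pq[\tau\leq t]\leq\mathcal M_s(\phi)$.
\qed

\subsection{Closed forms}
\label{s_forms}

In this subsection we work on~$\Z^d$ under $\IP\otimes\nu_\varrho$, which
is ergodic under the shifts. The constants are uniform for $\varrho$ in
compact subsets of~$(0,1)$.

A \emph{cocycle} is a family of random variables with
$\zeta_{z+z'}=\zeta_z+\zeta_{z'}\circ\theta_z$. Examples are the
\emph{gradients} $\chi\circ\theta_z-\chi$. We recall that a centered
cocycle in~$L^k$, $k=1,2$, is an $L^k$-limit of gradients. Indeed, if
$\chi_n$ is minus the average of~$\zeta_v$ over $v\in B(0,n)$, then
$\zeta_z-(\chi_n\circ\theta_z-\chi_n)$ is the average of
$\zeta_z\circ\theta_v$, which tends to zero by the ergodic theorem. In
particular,
\begin{equation}
\label{sublin}
 \av{|\zeta_z|}_\varrho=o(|z|)\quad\text{for each centered cocycle in }L^1 .
\end{equation}
On cocycles that depend only on~$\omega$, the quadratic forms
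$\sum_z\av{\omega_{0,z}\zeta_z^2}$ and $\sum_i\av{\zeta_{e_i}^2}$ are
equivalent, by Conditions~E and~K. The minimizing sequences
in~\eqref{defA} converge to $a\cdot\Phi_z$, where $\Phi$ is an
$\R^d$-valued cocycle, the harmonic coordinate. Thus $\Phi_z-z$ is a
limit of gradients of local functions, $\av{|\Phi_z|^2}\leq C|z|^2$, and
$\Phi$ is orthogonal to all gradients. It follows that
\begin{equation}
\label{Phi}
 \frac12\sum_z\av{\omega_{0,z}\,\zeta_z\,\Phi_z}=Aa
 \quad\text{for each cocycle $\zeta$ in $L^2(\IP)$ with }
 \av{\zeta_z}=a\cdot z .
\end{equation}

A \emph{form} is a shift covariant family of functions
$\xi_b(y,\eta)$, which depend also on~$\omega$ and are defined where
$\omega_b>0$. The scalar product of two forms is
\[
 (\xi,\xi')=\frac12\sum_b\av{\omega_b\,\eta_0\,\xi_b(0,\eta)\,\xi'_b(0,\eta)}_\varrho .
\]
A word of bonds with positive conductances, applied to a state, gives a
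path of states along which $\xi$ can be summed. We call $\xi$
\emph{closed} if almost surely its sum along every finite closed path
vanishes. The closed forms of finite norm make up a Hilbert
space~$\mathcal H$, which contains the forms $\nabla G_{a,\chi}$.

For $\xi\in\mathcal H$ and two particles $y,y'$, let $V^\xi(y,y')$ be the
sum of~$\xi$ along any path from $(y,\eta)$ to $(y',\eta)$. Such paths
exist by Lemma~\ref{exch}(i). Each word acts on the configuration as a
fixed permutation of the sites, and so preserves~$\nu_\varrho$. We
decompose according to the value of~$\ell_0$ and to the word, and apply
the Cauchy--Schwarz inequality under~$\nu_\varrho$. This gives
\begin{equation}
\label{Vbound}
 \Big\|\int|V^\xi(\pi_0,\pi_{e_i})|\,d\nu_\varrho\Big\|_{L^2(\IP)}
 \leq C\sum_\ell\nu_\varrho[\ell_0=\ell]^{1/2}\Lambda(\ell+2)\,\ell^{d+1}\|\xi\|
 \leq C\|\xi\| .
\end{equation}
So $z\mapsto V^\xi(\pi_0,\pi_z)$ is a cocycle in~$L^1$. Its mean is
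$a\cdot z$ for some vector~$a$, which we call the \emph{slope} of~$\xi$.
By~\eqref{Vbound}, $|a|\leq C\|\xi\|$. By stationarity,
$\nabla G_{a,\chi}$ has slope~$a$.

Let $\Theta^a\in\mathcal H$ be the limit of the minimizing sequences
$\nabla G_{a,\chi}$ in~\eqref{defD}. It has slope~$a$, it is orthogonal
to every $\nabla G_{0,\chi}$, and
\begin{equation}
\label{Theta}
 (\Theta^a,\nabla G_{a',\chi})=\varrho\,a'\cdot D(\varrho)a .
\end{equation}
In particular $\varrho\,a\cdot D(\varrho)a=\|\Theta^a\|^2\geq c|a|^2$,
as announced in Section~\ref{s_intro}.

For $v\neq0$ and a function $F(\omega,\eta)$, put
\[
 H_{v,F}(y,\eta)=\eta_0\eta_vF\cdot(\1{y=0}-\1{y=v}).
\]
The map~$T_b$ matches the particles of~$\eta$ with those of~$\eta^b$, so
that
\begin{equation}
\label{balanced}
 \sum_y\nabla_bH_{v,F}(y,\eta)=0\qquad\text{for all $b$ and }\eta .
\end{equation}
We call $\xi\in\mathcal H$ \emph{harmonic} if for all $v\neq0$ and all
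local~$F$,
\begin{equation}
\label{harm}
 \sum_b\Big\langle\omega_b\sum_y\xi_b(y,\eta)\,\nabla_bH_{v,F}(y,\eta)\Big\rangle_\varrho=0 .
\end{equation}
By stationarity, the left-hand side equals $2(\xi,\nabla\psi)$, where
$\psi$ is the sum of all the translates of~$H_{v,F}$. For local~$F$ this
sum is of the type $G_{0,\chi}$. Hence $\Theta^a$ is harmonic.

\begin{prop}
\label{liouville}
The only harmonic form of slope~$a$ is~$\Theta^a$. Moreover,
\begin{equation}
\label{flux}
 \frac12\sum_z\av{\omega_{0,z}\,\Phi_z\,\eta_0\eta_z\,V^{\Theta^a}(0,z)}_\varrho
 =\varrho\,(A-D(\varrho))\,a .
\end{equation}
\end{prop}

\pf Let $\xi$ be harmonic of slope zero, and write $V=V^\xi$. We have to
show that $\xi=0$.

We first extend~\eqref{harm} to nonlocal~$F$. Let
$\mathcal D(F)=\sum_b\av{\omega_b(F(\eta^b)-F(\eta))^2}_\varrho$. The
left-hand side of~\eqref{harm} is bounded by
$C\|\xi\|(\av{F^2}_\varrho+\mathcal D(F))^{1/2}$, since the bonds
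touching $\{0,v\}$ have bounded total conductance. Expand~$F$ in
products of the variables $\eta_x-\varrho$. Terms of different degrees
are orthogonal for~$\mathcal D$, and $\mathcal D(F)\leq Ck\av{F^2}_\varrho$
if $F$ has degree~$k$. So the local functions are dense for the above
norm, and \eqref{harm} holds for all $F\in L^2$ with
$\mathcal D(F)<\infty$.

Suppose that the ring of~$b$ takes the particles at $0$ and~$v$ to $0'$
and~$v'$. Since $\xi$ is closed,
\begin{equation}
\label{transport}
 V(v',0';\eta^b)=V(v,0;\eta)+\xi_b(0,\eta)-\xi_b(v,\eta).
\end{equation}
Let $\vartheta_n$ be the truncation at levels~$\pm n$.
By~\eqref{transport}, we may use $F=\eta_0\eta_v\vartheta_n(V(v,0))$
in~\eqref{harm}. Let $w_n(v)=n^{-d}w(v/n)$, where $w$ is an even smooth
probability density with compact support. Multiplying \eqref{harm} by
$w_n(v)$ and summing over~$v$, we obtain $(\xi,\nabla\psi_n)=0$, where
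\[
 \psi_n(y,\eta)=\sum_vw_n(v-y)\,\eta_v\,\vartheta_n(V(v,y)).
\]
Denote the right-hand side of~\eqref{transport} by~$V'_v$. On
$\{\eta_0=1\}$ we have $\nabla_b\psi_n(0,\eta)=\Sigma_b+\Sigma'_b$, with
\begin{align*}
 \Sigma_b&=\sum_vw_n(v)\,\eta_v\big(\vartheta_n(V'_v)-\vartheta_n(V(v,0))\big),\\
 \Sigma'_b&=\sum_v\big(w_n(v'-0')-w_n(v)\big)\,\eta_v\,\vartheta_n(V'_v).
\end{align*}
We claim that $\nabla\psi_n$ is bounded in~$\mathcal H$. First,
$|\Sigma_b|\leq C|\xi_b(0)|+\sum_vw_n(v)|\xi_b(v)|$, so that
$\|\Sigma\|\leq C\|\xi\|$ by Jensen's inequality and stationarity. If the
tagged particle jumps by~$z$, then $|\Sigma'_b|\leq C|z|$. If another
particle jumps from~$v$ to $v+z$, then
$|\Sigma'_b|\leq n|w_n(v+z)-w_n(v)|$, and the squares of these bounds
have sum over~$v$ at most $Cn^{-d}|z|^2$. So $\|\Sigma'\|\leq C$ by
Condition~K.

Now fix~$b$ and let $n\to\infty$. As $\|\xi\|<\infty$, we have
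$\av{\omega_b\xi_b(v)^2}_\varrho\to0$ when $|v|\to\infty$. As the slope
is zero, \eqref{sublin} gives $\av{\eta_0\eta_v|V(v,0)|}_\varrho=o(|v|)$.
Finally, $\sum_vw_n(v)\eta_v\to\varrho$. Therefore
$\Sigma_b\to\varrho\,\xi_b(0)$ and $\Sigma'_b\to0$ in probability on
$\{\omega_b>0,\eta_0=1\}$. Together with the bound on the norms, this
shows that $\nabla\psi_n\to\varrho\,\xi$ weakly. Hence
$\varrho\|\xi\|^2=\lim(\xi,\nabla\psi_n)=0$.

To prove~\eqref{flux}, denote by $J(\xi)$ its left-hand side with $\xi$
in place of~$\Theta^a$. By~\eqref{Vbound} and Condition~K, $J$ is
continuous on~$\mathcal H$. Let $\nabla\Phi$ be the vector of forms that
equals~$\Phi_z$ when the tagged particle jumps from~$0$ to~$z$, and zero
when it does not move. Its coordinates are limits of forms
$\nabla G_{e_i,\chi}$, so $(\Theta^a,\nabla\Phi)=\varrho D(\varrho)a$
by~\eqref{Theta}. Let $\xi=\nabla G_{a,\chi}$ and
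$\bar\chi=\int\eta_0\chi\,d\nu_\varrho$. The cases $\eta_z=1$ and
$\eta_z=0$ combine to give
\begin{align*}
 J(\xi)+(\xi,\nabla\Phi)
 &=\frac12\sum_z\av{\omega_{0,z}\Phi_z\,\eta_0
 \big(G_{a,\chi}(z,\eta^{\{0,z\}})-G_{a,\chi}(0,\eta)\big)}_\varrho\\
 &=\frac12\sum_z\av{\omega_{0,z}\Phi_z
 (\varrho\,a\cdot z+\bar\chi\circ\theta_z-\bar\chi)}=\varrho Aa ,
\end{align*}
by~\eqref{Phi}. Letting $\xi\to\Theta^a$, we obtain~\eqref{flux}.
\qed

\section{Proofs of Theorems~\ref{main} and~\ref{uniform}}
\label{s_proof}

From now on the initial states satisfy Condition~I. We proceed as
follows.
\begin{itemize}
\item In Lemma~\ref{heat} we homogenize the equation of a lone walker
with a forcing term.
\item In Lemma~\ref{loceq} we deduce local equilibrium for the uncoloured
configuration.
\item In Proposition~\ref{bounded} we show that \emph{bounded} solutions
converge to solutions of~\eqref{FP}. The forcing term is identified by
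Proposition~\ref{liouville}.
\item Proposition~\ref{conf} gives tightness, and reduces the law of the
tagged particle to a bounded solution. We finish by proving that the
limit leaves~$u_0$ in only one way.
\end{itemize}

Fix $0\leq s<T$. For functions $F_N(t,x,\eta)$ and $F(t,u,\omega,\eta)$
put
\[
 [F_N]_N=\int_s^TN^{-d}\sum_x\Eq F_N(t,x,\eta_{tN^2})\,dt,\qquad
 [F]=\int_s^T\!\!\int_\T\av{F(t,u,\cdot,\cdot)}_{\rho(t,u)}\,du\,dt .
\]
A \emph{test function} is a continuous $\varphi(t,u,\omega,\eta)$ that
depends on finitely many coordinates of $(\omega,\eta)$. We write
$\varphi_N(t,x,\eta)=\varphi(t,x/N,\theta_x\omega^N,\theta_x\eta)$. By the
ergodic theorem, for $\IP$-almost every environment,
\begin{equation}
\label{ergodic}
 [\varphi_N]_N\to[\varphi]
\end{equation}
for all test functions that do not depend on~$\eta$. We fix such an
environment, satisfying the bounds of Conditions~E and~K. Nothing else is
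required of it. Lemma~\ref{loceq} will extend~\eqref{ergodic} to all test
functions; until then we consider only functions that do not depend
on~$\eta$.

We write $F_N\rightharpoonup F$ if $[F_N\varphi_N]_N\to[F\varphi]$ for all
test functions. By~\eqref{ergodic} and H\"older's inequality, if
$[|F_N|^k]_N$ is bounded for some $k>1$, then $F_N\rightharpoonup F$
along a subsequence, and $[|F|^k]\leq\liminf[|F_N|^k]_N$ along it. In
that case also $F_N(t,x+z,\eta)\rightharpoonup F\circ\theta_z$. Let
$\partial_z^NF(x)=N(F(x+z)-F(x))$. Functions on~$\T_N$ are identified
with step functions on~$\T$.

\begin{lm}
\label{heat}
Let $f^N(t,x)$ be uniformly bounded, and let $j^N_z(t,x)$ satisfy
$[(j_z^N)^2]_N\leq C|z|^2$. Suppose that for all $F:\T_N\to\R$,
\begin{equation}
\label{weak}
 \frac d{dt}\sum_xf^NF=-\frac12\sum_{x,z}\omega^N_{x,x+z}
 \big(\partial^N_zf^N-j^N_z\big)\,\partial^N_zF .
\end{equation}
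Then, along a subsequence, $j^N_z\rightharpoonup j_z$ for all~$z$, and
$f^N\to f$ in $L^2([s,T]\times\T)$ and weakly at each time. The limit
belongs to $L^2([s,T];H^1)$ and is a weak solution of
\[
 \partial_tf=\dv\Big(A\nabla f-\frac12\sum_z\av{\omega_{0,z}\,j_z\,\Phi_z}\Big).
\]
\end{lm}

\pf Take $F=f^N(t,\cdot)$ in~\eqref{weak}. With Conditions~E and~K this
gives $[(\partial^N_zf^N)^2]_N\leq C|z|^2$. By~\eqref{weak} again, the
integrals of~$f^N$ against a smooth function are equicontinuous in time.
These two facts give the stated convergence of~$f^N$, and $f\in L^2H^1$.
We may assume that $\partial^N_zf^N\rightharpoonup\zeta_z$. For almost
every $(t,u)$, the family $\zeta$ is a cocycle in $L^2(\IP)$ with mean
$z\cdot\nabla f$.

Now test~\eqref{weak} with $N^{-1}\phi(t,x/N)\chi(\theta_x\omega^N)$,
where $\phi$ is smooth and $\chi$ is local. The sums over~$z$ converge
uniformly in~$N$, by Condition~K. In the limit we find
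\[
 \sum_z\av{\omega_{0,z}(\zeta_z-j_z)(\chi\circ\theta_z-\chi)}=0
 \qquad\text{for almost every }(t,u).
\]
Testing with $\phi(t,x/N)$, we find that $\partial_tf$ is the divergence
of $\frac12\sum_z\av{\omega_{0,z}(\zeta_z-j_z)z}$. By the last display,
the factor~$z$ here can be replaced by~$\Phi_z$. It remains to
use~\eqref{Phi}.
\qed

\begin{lm}
\label{loceq}
Let $s>0$.
\begin{itemize}
\item[(i)] There is $\sigma'>0$ such that
$\sigma'\leq\rho^N_t\leq1-\sigma'$ on~$\T_N$, for all $t\geq sN^2$ and all
large~$N$.
\item[(ii)] For each finite $B\subset\Z^d$ there are sets $\mathcal R_N$
of triples $(t,x,\eta)$ with $[\mathbf 1_{\mathcal R_N^c}]_N\to0$, which
are invariant under rearrangements of~$\eta$ in $x+B$. Uniformly
on~$\mathcal R_N$, these rearrangements change $\mu_{tN^2}(\eta)$ by a
factor $1+o(1)$.
\item[(iii)] The convergence \eqref{ergodic} holds for all test functions.
\end{itemize}
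\end{lm}

\pf Apply Lemma~\ref{heat} on $[0,T]$ with $j^N=0$. It shows that
$\rho^N_{tN^2}\to\rho(t,\cdot)$ in $L^2([0,T]\times\T)$, and weakly at
each time. So for fixed $\eps>0$ and large~$N$, the averages
$\mathcal A_{\eps N}\rho^N_{sN^2/2}$ are bounded away from $0$ and~$1$ by
a constant that does not depend on~$\eps$. We may assume that $s\leq1$.
Then \eqref{smooth}, with $\eps$ small, gives~(i) at time $sN^2$, and the
maximum principle gives it at later times.

The derivative of the entropy of~$\mu_t$ is at least
$c\sum_b\omega_b^N(\sum_\eta|\mu_t(\eta^b)-\mu_t(\eta)|)^2$, and this
entropy is at most $N^d\log2$. Write a permutation of~$B$ as a product of
nearest-neighbor transpositions, and let $\eta'$ be the result of its
action on $x+B$. We obtain
\[
 \int_s^TN^{-d}\sum_x\sum_\eta|\mu_{tN^2}(\eta')-\mu_{tN^2}(\eta)|\,dt\leq C/N .
\]
Let $\mathcal R_N$ be the set where the weights of any two rearrangements
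of~$\eta$ in $x+B$ have ratio at most $1+N^{-1/2}$. Then (ii) follows from
Markov's inequality.

For~(iii), consider a limit point of the measures
$\varphi\mapsto[\varphi_N]_N$, which live on a compact space. We know its
marginal in $(t,u,\omega)$. Given these variables, $\eta$ is exchangeable
by~(ii). By~\eqref{neg} and the $L^2$ convergence of~$\rho^N$, the
density of~$\eta$ in $B(0,n)$ is within $Cn^{-d/2}$ of $\rho(t,u)$
in~$L^2$ of the limit measure. By de~Finetti's theorem, the conditional
law of~$\eta$ is $\nu_{\rho(t,u)}$.
\qed

\begin{prop}
\label{bounded}
Let $0<s<T$, and let $g=g^N$ be solutions on $[sN^2,\infty)$ with
$0\leq g\leq M$. Put $f^N(t,x)=\Eq\,g_{tN^2}(x,\eta_{tN^2})$. Then for
every continuous $\phi:\T\to\R$,
\[
 N^{-d}\sum_x\Big(f^N(T,x)\,\phi(x/N)-f^N(s,x)\,Q_{s,T}\phi(x/N)\Big)\to0 .
\]
\end{prop}

\pf We pass to subsequences without further mention.

\smallskip\noindent\textit{Step 1: compactness.}
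Both $g_t\mathfrak m_t$ and $\mathfrak m_t$ solve the forward equation,
and the jump rates are symmetric. Hence
\[
 \frac d{dt}\Eq\sum_yg_t(y)^2=-\Eq\sum_y\sum_b\omega_b^N(\nabla_bg_t(y))^2 .
\]
For a bond~$b$ of~$\Z^d$ let
$\xi^N_b(t,x,\eta)=N\eta_x\nabla_{x+b}\,g_{tN^2}(x,\eta)$. By the last
identity, the sum of $[\omega^N_{x+b}(\xi_b^N)^2]_N$ over any finite set
of bonds is at most~$M^2$ for large~$N$. So
$(\omega^N_{x+b})^{1/2}\xi^N_b$ has a limit, which we write as
$\omega_b^{1/2}\xi_b(0,\eta)$ on $\{\omega_b>0\}$. For almost every
$(t,u)$ this defines a form~$\xi$ of finite norm, at density $\rho(t,u)$.

Let $V_i^N=\partial^N_{e_i}\bar g$. Proposition~\ref{grad} with
$\alpha=2$ gives $[(V^N_i)^2/W(\ell_x)]_N\leq C$. The moments of
$W(\ell_x)$ are bounded, by Lemma~\ref{loceq}(i) and~\eqref{tail}.
Therefore
\begin{equation}
\label{VN}
 [|V_i^N|^{3/2}]_N\leq C,\qquad[(\Eq|V_i^N|)^2]_N\leq C .
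\end{equation}
Let $V^N_i\rightharpoonup V_i$ and $\bar g\rightharpoonup\gamma$.
By~\eqref{VN}, $\gamma$ is shift invariant, and so it is a function of
$(t,u)$ only. Summation by parts gives
$\av{V_i}_{\rho}=\partial\gamma/\partial u_i$.

By~\eqref{newton}, $f^N$ satisfies~\eqref{weak} with
$j^N_z=\Eq[\eta_x\eta_{x+z}\,\partial_z^N\bar g(x)]$, and
$[(j_z^N)^2]_N\leq C|z|^2$ by~\eqref{VN}. So Lemma~\ref{heat} applies.
Since $f^N=\Eq[\eta_x\bar g(x)]$, the limit is $f=\rho\gamma$.

\smallskip\noindent\textit{Step 2: $\xi$ is closed and has slope $\nabla\gamma$.}
Fix a box $B\subset\Z^d$, a state $(y_0,\zeta)$ on~$B$, and a word
$b_1,\dots,b_k$ in~$B$. Let $y_j$ be the position of the tagged particle
after $j$ moves. On the event that $\theta_x\eta=\zeta$ on~$B$, let
$\eta^{(j)}$ be the configuration after $j$ moves of the word translated
by~$x$. Then
\begin{equation}
\label{telescope}
 N\big(g(x+y_k,\eta^{(k)})-g(x+y_0,\eta)\big)
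 =\sum_{j=0}^{k-1}\xi^N_{b_{j+1}-y_j}(t,x+y_j,\eta^{(j)}).
\end{equation}
Multiply this by the indicator of that event, by
$\mathbf 1_{\mathcal R_N}\prod_j(\omega^N_{x+b_j})^{1/2}$, and by a test
function of $(t,u,\omega)$, and apply $[\,\cdot\,]_N$. In the $j$th term
take $\eta^{(j)}$ as the new variable. By Lemma~\ref{loceq}(ii) and the
$L^2$ bound on~$\xi^N$, this changes the term by~$o(1)$, and so does the
subsequent removal of~$\mathbf 1_{\mathcal R_N}$. Hence the right-hand
side converges to the sum of~$\xi$ along the path, tested against the
same functions.

If the path is closed, the left-hand side of~\eqref{telescope} vanishes.
As $B$ and $\zeta$ are arbitrary, $\xi$ is closed for almost every
$(t,u)$. Next, let $\zeta$ determine $\pi_0$ and~$\pi_{e_i}$, and let the
path go from $(\pi_0,\zeta)$ to $(\pi_{e_i},\zeta)$. Then the left-hand
side is~$V_i^N$, and \eqref{VN} allows us to remove
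$\mathbf 1_{\mathcal R_N}$ there too. We conclude that
$V_i=V^\xi(\pi_0,\pi_{e_i})$. So $\xi$ has slope $\nabla\gamma$, and for
each $y\in\Z^d$,
\begin{equation}
\label{U}
 \partial^N_y\bar g\rightharpoonup U(y,\eta):=V^\xi(\pi_0,\pi_y).
\end{equation}

\smallskip\noindent\textit{Step 3: $\xi$ is harmonic.}
Let $H=H_{v,F}$ with $F$ local, and let $H^x$ be its translate to
$x\in\T_N$, in the environment~$\omega^N$. In macroscopic time, the
forward equation and~\eqref{balanced} give
\[
 \frac1N\frac d{dt}\Eq\sum_yg(y)H^x(y)
 =\sum_b\omega_b^N\,\Eq\sum_yN\big(\bar g(y)-\bar g(x)\big)\nabla_bH^x(y).
\]
Multiply by $N^{-d}\phi(t,x/N)$, with $\phi$ smooth, sum over~$x$ and
integrate in time. The left-hand side is $O(1/N)$. On the right, only the
bonds that touch a fixed neighborhood of~$x$ contribute, and a bond of
displacement~$z$ contributes at most $Cp(z)|z|$, by~\eqref{VN}. By
dominated convergence and~\eqref{U}, for almost every $(t,u)$,
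\[
 0=\sum_b\Big\langle\omega_b\sum_yU(y,\eta)\nabla_bH(y,\eta)\Big\rangle_\rho
 =-\frac12\sum_b\Big\langle\omega_b\sum_y\nabla_bU(y,\eta)\nabla_bH(y,\eta)\Big\rangle_\rho .
\]
The second equality holds because $T_b$ is a measure preserving
involution. Since $\xi$ is closed, $\nabla_bU(y,\eta)-\xi_b(y,\eta)$ does
not depend on the particle~$y$. By~\eqref{balanced} we may thus replace
$\nabla_bU$ by~$\xi_b$, and we get~\eqref{harm}. A countable dense family
of functions~$F$ suffices, so $\xi$ is harmonic for almost every $(t,u)$.

\smallskip\noindent\textit{Step 4: the equation.}
By Proposition~\ref{liouville}, $\xi=\Theta^{\nabla\gamma}$.
By~\eqref{U}, $j_z=\int\eta_0\eta_zV^\xi(0,z)\,d\nu_\rho$. So
Lemma~\ref{heat} and~\eqref{flux} give
\[
 \partial_tf=\dv\Big(A\nabla f-\rho\,(A-D(\rho))\nabla\frac f\rho\Big),
\]
which is~\eqref{FP}. By uniqueness,
$\int f(T)\phi=\int f(s)\,Q_{s,T}\phi$. As $f^N$ converges weakly at the
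times $s$ and~$T$, the proposition follows.
\qed

\noindent\textit{Proof of Theorem~\ref{main}.}
\textit{Tightness.} Fix $0<s<T$. Expanding the product
$\prod_x(1+\lambda\eta_x)$, $\lambda\geq0$, and using~\eqref{neg}, we get
Chernoff's bound for the number of particles in a ball, and likewise for
the number of holes. So by Lemma~\ref{loceq}(i), at each time
$t\geq sN^2$ the configuration is $\sigma'/2$-mixed on~$\T_N$ with
probability at least $1-e^{-cN^{d/3}}$. A single jump cannot make such a
configuration fail to be $\sigma'/3$-mixed, and the total jump rate is at
most~$CN^d$. Hence, with probability tending to one, $\eta_t$ is
$\sigma'/3$-mixed on~$\T_N$ for all $t\in[sN^2,TN^2]$.

Let $\upsilon_N\leq T$ be stopping times, let $\delta_N\to0$, and let $r$
be small. If $\upsilon_N\leq s$, we apply Proposition~\ref{conf}(ii) at
time zero. If $\upsilon_N>s$, we apply it at time $\upsilon_NN^2$, by the
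strong Markov property. For $s<r^2/2$ this gives
\[
 \limsup_{N\to\infty}
 \Pq\big[|Z^N_{\upsilon_N+\delta_N}-Z^N_{\upsilon_N}|>2r\big]
 \leq C(s/r^2)^{1/12},
\]
with $C$ independent of~$s$. Letting $s\to0$, we obtain Aldous' criterion
for tightness. The expected number of jumps of~$Z^N$ longer than~$r$
before time~$T$ is at most $TN^2\sum_{|z|>rN}p(z)$, which tends to zero.
So every limit point~$Y$ is continuous. Proposition~\ref{conf}(ii) also
gives $P[|Y_t-u_0|>r]\leq C(t/r^2)^{1/12}$ for $\sqrt t\leq r\leq r_1$.
This implies property~(ii) of the theorem.

\smallskip\noindent\textit{The Markov property.}
Let $\lambda_t$ be the law of $(X_t,\eta_t)$. The total mass of the
positive part $(\lambda_t-MN^{-d}\mathfrak m_t)_+$ is nonincreasing
in~$t$. By Proposition~\ref{conf} with $r=r_1$, at time $t_N+s'R^2$ it is
at most
\[
 C(s')^{1/12}+Ct_N/R+C(Mr_1^d)^{1-\alpha}(s')^{-1/7}.
\]
Given $s,\eps>0$, choose $s'$ small and then $M$ large. For large~$N$
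this mass is then at most~$\eps$ at time~$sN^2$.

Let $G$ be a continuous function, with values in $[0,1]$, of the
positions at finitely many times in $[0,s]$. The measure
$\lambda^G=\Eq[G(Z^N);(X_{sN^2},\eta_{sN^2})\in\cdot\,]$ is dominated by
$\lambda_{sN^2}$. So it differs by a mass at most~$\eps$ from
$N^{-d}g\,\mathfrak m_{sN^2}$, where
$g=M\wedge(N^d\lambda^G/\mathfrak m_{sN^2})$. The solution started
from~$g$ remains in $[0,M]$, and Proposition~\ref{bounded} applies to it.
Letting $N\to\infty$ and then $\eps\to0$, we get
\[
 E[G(Y)\,\phi(Y_T)]=E[G(Y)\,Q_{s,T}\phi(Y_s)],\qquad 0<s<T.
\]
This is property~(i).

\smallskip\noindent\textit{Uniqueness.}
Let $Y$ and $Y'$ satisfy (i) and~(ii), and let $\delta(t)$ be the total
variation distance between the laws of $Y_t$ and~$Y'_t$. It is
nonincreasing on $(0,\infty)$. It is enough to show that its
limit~$\delta$ at zero vanishes. Suppose that $\delta>0$. By~(ii), there
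is~$K$ such that for small~$t$ the positive and negative parts of the
difference of the two laws each give mass at least $\delta/2$ to
$B(u_0,K\sqrt t)$.

By Condition~I, $\sigma\leq\rho_0\leq1-\sigma$ almost everywhere
near~$u_0$. So for small~$t$, on $[t,2t]\times B(u_0,2K\sqrt t)$ we have
$\sigma/2\leq\rho\leq1-\sigma/2$ and $|\nabla\rho|\leq C/\sqrt t$. After
diffusive rescaling of this cylinder to unit size, the ellipticity and
the coefficients of~\eqref{FP} are bounded uniformly in~$t$. For such
equations the Green function of the cylinder is bounded below in the
interior, by a constant that depends only on these bounds~\cite{Aro}.
As $q$ dominates this Green function,
\[
 q(t,u;2t,v)\geq c\,t^{-d/2}\qquad\text{for }u,v\in B(u_0,K\sqrt t).
\]
Hence $\delta(2t)\leq\delta(t)-c\,\delta$ for all small~$t$, which is
impossible. So all limit points have the same law, and
Theorem~\ref{main} is proved.
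\qed

\noindent\textit{Proof of Theorem~\ref{uniform}.}
In~(i), Hoeffding's inequality and the Borel--Cantelli lemma show that
Condition~I holds almost surely, for any coupling of the initial
configurations. Theorem~\ref{main} gives the almost sure statement, and
dominated convergence gives the averaged one.

In~(ii), Theorem~\ref{main} applies, along any subsequence, to any
particles~$x_N$ for which $x_N/N$ converges. Every point of~$\T$ is such
a limit. A diagonal argument then shows that $u\mapsto E^u[F(Y)]$ is
continuous. Let $x_N$ attain the maximum in~(ii). Along any subsequence
with $x_N/N\to u$, both terms of the difference tend to $E^u[F(Y)]$.
Since $\T$ is compact, the maximum tends to zero.
\qed

\end{document}
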